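\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ks}{\mathrm{ks}}
\DeclareMathOperator{\Aut}{Aut}
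\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{Hurwitz theory of elliptic curves in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} The generating function for simply branched genus $g$ covers of a complex elliptic curve is a quasimodular form, by work of Dijkgraaf and Kaneko-Zagier from 1995. We count these covers, in every genus and degree, for every elliptic curve in odd characteristic $p$, when the branch points are general. The answer depends only on whether the curve is ordinary or supersingular. For an ordinary curve it is an explicit quasimodular form of weight $6g-6$ for $\Gamma_0(p)$. For a supersingular curve it is an explicit quasimodular form for $\Gamma_0(p^2)$, built from the first one and its Atkin-Lehner transform. That transform is a trace on the $p$th tensor power of Fock space, twisted by the cyclic rotation of the factors. \end{abstract}

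\maketitle

\section*{Introductory remarks}

Quasimodularity in Hurwitz theory was established for simple covers of an elliptic curve in \cite{dijk,kz}, for arbitrary ramification and for the pillowcase in \cite{eo1,eo2}, and for the remaining elliptic orbifolds by Engel \cite{engel1,engel2}. Each proof starts from Riemann's existence theorem, which turns covers into permutations. In characteristic $p$, the resulting numbers remain correct in degree less than $p$, see \cite{fulton}. In higher degree some covers have bad reduction, and there is no known substitute for the existence theorem. The tame fundamental group of a punctured elliptic curve even varies with the curve \cite{tam}. Exact counts are known for special families, such as the four-point covers of Bouw-Wewers \cite{bw} and Bouw-Osserman \cite{bo}. But a generating function involves all degrees at once.

We show that quasimodularity survives, and that the characteristic becomes the level. Theorem \ref{main} gives the number of simply branched covers of any elliptic curve in odd characteristic, with general branch points. For example, the numbers of genus two covers begin as follows:
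$$\begin{array}{l|ccccc} \textrm{degree} & 2&3&4&5&6 \\ \hline \textrm{over }\C & 2&16&60&160&360 \\ p=3,\textrm{ ordinary} & 2&4&24&52&90 \\ p=3,\textrm{ supersingular} & 2&4&24&52&72 \end{array}$$
The supersingular case is the main difficulty, because such a curve cannot be degenerated. We deform it to an ordinary curve and count the covers which become inseparable in the limit. They are governed by curves carrying an exact holomorphic differential, and these turn out to be enumerated by a trace twisted by the rotation operator $\mathfrak{R}_p$ of \cite{engel2}. We do not treat higher ramification or orbifold targets.

Several of the tools are borrowed. Graph sums for complex covers are due to Dijkgraaf \cite{dijk}, and their tropical meaning to B\"ohm-Bringmann-Buchholz-Markwig \cite{bbbm}. We deduce their modularity from a theorem of Li-Zhou \cite{lz}. The description of bad reduction by exact and logarithmic differentials and by the slopes of the different comes from the theory of wild covers, see \cite{wewers,ctt,hippold}. Our two obstruction theories are infinitesimal forms of the exact sequences of Artin-Milne \cite{am}.

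\section{Rotation traces and covers of the Tate curve}

Fix an odd prime $p$ and a genus $g\geq 2$. Set $n=2g-2$ and $\zeta=e^{2\pi i/p}$.

\begin{definition} Let $E$ be an elliptic curve over an algebraically closed field $k$ of characteristic $p$. Let $y=(y_1,\dots,y_n)$ be a geometric generic point of $E^n$. The {\it Hurwitz number} $N_{g,d}(E)$ is the number of separable degree $d$ maps $f\colon X\to E$ from a smooth connected genus $g$ curve which are branched over each $y_i$, weighted by $1/|\Aut f|$. \end{definition}

Such a map has one simple ramification point $x_i$ over each $y_i$. The stack of these maps is \'etale over $E^n$, so the count is the same for all $y$ in a dense open subset of $E^n(k)$.

\begin{definition} Let $\Gamma$ range over the connected loopless trivalent graphs with vertex set $\{1,\dots,n\}$. Orient each edge toward its larger vertex, and let $\Aut\Gamma$ be the group of automorphisms fixing the vertices. A {\it flow} is an element of $H_1(\Gamma,\Z)$ or $H_1(\Gamma,\F_p)$, viewed as a function on edges. Define
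\begin{align*} F_g(q)&:=\sum_\Gamma\frac{1}{|\Aut\Gamma|}\sum_{w\,:\,p\nmid w_e}\ \prod_e\frac{w_e}{1-q^{w_e}},\\ F_g^\vee(q)&:=\sum_\Gamma\frac{1}{|\Aut\Gamma|}\sum_{j\,:\,j_e\neq 0}\ \sum_{w\,:\,w_e\neq 0}\ \prod_e\frac{w_e}{1-\zeta^{j_e}q^{w_e}}.\end{align*}
Here $w$ is an integer flow, $j$ is an $\F_p$-flow, and the conditions are imposed on every edge $e$. \end{definition}

\begin{remark} In the notation of \cite{engel2}, let $\alpha_w^{r/p}$ be the Heisenberg operators on the $r$th factor of $\mathbb{L}^{\otimes p}$, and let $H$ be the sum of the energies of the factors. Put $\beta_w^j=p^{-1/2}\sum_r\zeta^{jr}\alpha_w^{r/p}$ and $\mathcal{W}=\frac16\sum\beta_{w_1}^{j_1}\beta_{w_2}^{j_2}\beta_{w_3}^{j_3}$, summed over non-zero indices with $\sum w_i=0$ and $\sum j_i=0$. Wick's theorem gives
$$\sum_{g\geq 2}F_g^\vee(q)\frac{t^{2g-2}}{(2g-2)!}=\log\frac{tr_{\mathbb{L}^{\otimes p}}\,q^He^{t\mathcal{W}}\,\mathfrak{R}_p}{tr_{\mathbb{L}^{\otimes p}}\,q^H\,\mathfrak{R}_p}.$$ \end{remark}

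Write $(\sum a_dq^d)|U_p=\sum a_{pd}q^d$, and set
$$\Theta_g:=F_g|U_p+p^{3g-4}F_g^\vee.$$
The Atkin-Lehner involution in weight $\kappa$ is $(f|W_p)(\tau)=p^{-\kappa/2}\tau^{-\kappa}f(-1/p\tau)$. It acts on quasimodular forms through their almost holomorphic completions. Our main result is:

\begin{theorem}\label{main} Let $E$ be an elliptic curve over an algebraically closed field of odd characteristic $p$. If $E$ is ordinary, then
$$\sum_dN_{g,d}(E)\,q^d=F_g(q),$$
a quasimodular form of weight $6g-6$ for $\Gamma_0(p)$. If $E$ is supersingular, then
$$\sum_dN_{g,d}(E)\,q^d=F_g(q)+p^{3g-4}F_g^\vee(q^p)-p^{3g-5}\Theta_g(q^{p^2}),$$
a quasimodular form of weight $6g-6$ for $\Gamma_0(p^2)$. \end{theorem}

In this section we prove the modularity and treat the generic elliptic curve. The next section specializes to $E$.

\begin{proposition}\label{modular} The series $F_g$ is quasimodular of weight $6g-6$ for $\Gamma_0(p)$, and $F_g^\vee=F_g|W_p$. The series $\Theta_g$ is quasimodular of the same weight for $SL_2(\Z)$. \end{proposition}

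\begin{proof} Let $\chi\colon\Lambda\to\langle\zeta\rangle$ be a non-trivial character of a lattice in $\C$. The associated flat bundle has no cohomology. So there is a unique function $\wp_\chi$, holomorphic off $\Lambda$, with $\wp_\chi(z+\lambda)=\chi(\lambda)\wp_\chi(z)$ and $\wp_\chi(z)=(2\pi iz)^{-2}+O(1)$ at $0$. Suppose $\Lambda=\Z\oplus\Z\tau$ and $\chi(1)=\zeta^r$. Shifting the contour for a Fourier coefficient by $\tau$ gives
$$\wp_\chi(z)=\sum_{w\in r/p+\Z}\frac{w\,e^{2\pi iwz}}{1-\chi(\tau)^{-1}e^{2\pi i w\tau}}\qquad\textrm{for }0<{\rm Im}\,z<{\rm Im}\,\tau.$$
Define
$$\Phi_\chi(z_1,\dots,z_n):=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{j\,:\,j_e\neq0}\ \prod_{e\,:\,a\to b}\wp_{\chi^{j_e}}(z_b-z_a).$$
This function is elliptic in each variable because $j$ is a flow. Its poles lie on the diagonals. It is symmetric because $\wp_{\chi^{-1}}(z)=\wp_\chi(-z)$, and it depends on $\chi$ only through $\ker\chi$.

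By \cite[Theorem 3.4]{lz}, for an elliptic function with poles on the diagonals, the regularized integral over $(\C/\Lambda)^n$ against the volume form of mass one is a polynomial in $1/{\rm Im}\,\tau$ with holomorphic coefficients. Its constant term is the average of the $n!$ ordered $A$-cycle integrals. For $\Phi_\chi$ these are all equal, and the Fourier expansion evaluates them. The $p+1$ kernels give
\begin{align}\label{orbit}F_g^\vee(\tau)\qquad\textrm{and}\qquad p^{3-3g}F_g\left(\tfrac{\tau+m}{p}\right),\quad m\textrm{ mod }p,\end{align}
for $\chi(1)=1$ and for $(\chi(1),\chi(\tau))=(\zeta,\zeta^{-m})$ respectively.

The regularized integral is conformally invariant \cite{lz}. It is therefore a function of $(\Lambda,\ker\chi)$, homogeneous of degree $6-6g$. So $SL_2(\Z)$, acting in weight $6g-6$, permutes the completions of (\ref{orbit}) as it permutes the kernels. The stabilizer of the first is $\Gamma_0(p)$. The substitution $\tau\mapsto-1/\tau$ exchanges it with the term $m=0$, so $F_g^\vee=F_g|W_p$. The sum of all terms is $p^{4-3g}\Theta_g$. Finally, the coefficients of the graph sums grow polynomially, which gives holomorphy at the cusps. \end{proof}

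For a smooth curve $X$ over a ring of characteristic $p$, let $X^{(p)}$ be its base change by Frobenius. The {\it Cartier operator} $\cC$ is a linear map from differentials on $X$ to differentials on $X^{(p)}$. It commutes with base change, pullback, and trace, and it is Serre dual to Frobenius. A differential $u$ is {\it exact} if $\cC u=0$ and {\it logarithmic} if $\cC u=u^{(p)}$. Given an invariant differential $dz$ on $E$ and a map $h\colon X\to E$, we write $dh:=h^*dz$.

Let $K$ be a complete algebraically closed valued field of characteristic $p$. Suppose $\eta$ is a differential on a genus $g$ curve $X/K$ with distinct zeroes $x_1,\dots,x_n$, and $\cC\eta=c\,\eta^{(p)}$ with $|c|\leq1$. Let $X_v$ be the normalized components of the stable reduction of $(X,x_1,\dots,x_n)$. Choose $\pi_v\in K$ so that $\eta/\pi_v$ reduces to a non-zero differential $u_v$ on $X_v$, and let $\delta_v$ be the valuation of $\pi_v$. Away from the nodes, the divisor of $u_v$ is the sum of the marked points on $X_v$.

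\begin{lemma}\label{levels} If $|c|=1$, then all $\delta_v\geq0$. If all $\delta_v=0$, then each $u_v$ has simple poles at the nodes. If $\delta_v$ is positive and maximal, then $u_v$ is exact, it has a pole at every branch of a node on $X_v$, and $X_v$ contains at least two marked points. \end{lemma}

\begin{proof} We have $\cC(\eta/\pi_v)=c\pi_v^{p-1}(\eta/\pi_v)^{(p)}$, and the left side is integral along $X_v$. This proves the first claim, and that $u_v$ is exact if $\delta_v>0$. On the annulus over a node, $\eta$ has no zeroes. So the slope of its valuation, leaving $X_v$, is constant and equal to ${\rm ord}(u_v)+1$. This gives the claims about poles.

The poles of an exact differential have order at least two. So in the last case, if $X_v$ has genus $g_v$ and $\nu_v$ branches of nodes, it has at least $2g_v-2+2\nu_v$ marked points. If $\nu_v=0$ it has all $n$. Otherwise, fewer than two would force $(g_v,\nu_v)=(0,1)$, contradicting stability. \end{proof}

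The {\it mass} of a zero-dimensional Deligne-Mumford stack is the sum, over its geometric points, of the length of the deformation ring divided by the number of automorphisms.

Let $(E,y)$ be generic over $\F_p$, and choose $dz$ logarithmic. Consider tuples $(X,x,h,\eta)$, where $h\colon X\to E$ has degree $m>0$ and may be inseparable, $h(x_i)=y_i$, and $\eta$ is logarithmic with divisor $\sum x_i$. Then $\Tr_h\eta=a\,dz$ for some $a\in\F_p$. Let $T_a(m)$ be the mass of the stack of such tuples. Scaling $\eta$ shows that $T_a=T_1$ for all $a\neq0$.

\begin{proposition}\label{tate} For the generic elliptic curve $E$ we have
$$\sum_dN_{g,d}(E)\,q^d=F_g(q),\qquad\sum_m\big(T_0(m)-T_1(m)\big)\,q^m=F_g^\vee(q).$$ \end{proposition}

\begin{proof} Take $E=K^\times/\fq^\Z$ and $1=|y_1|>\dots>|y_n|>|\fq|$. Since $j(E)$ is transcendental and annuli are uncountable, we may choose $(E,y)$ generic. Let $(X,x,h,\eta)$ be a tuple as above. On the tube over the smooth part of a component of the stable reduction, $h$ lifts to a unit of constant absolute value. So each component has at most one marked point. By Lemma \ref{levels}, all $\delta_v=0$, and $X_v$ has $2g_v-2+\nu_v$ marked points. By stability this number is $1$, and the residue theorem excludes $\nu_v=1$. Thus $X$ is a Mumford curve with a trivalent dual graph $\Gamma$, whose vertices are labelled by the $x_i$. The residues of $\eta$ form a nowhere zero $\F_p$-flow $j$. In particular $\Gamma$ has no loops.

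Conversely, fix $\Gamma$. Mumford curves with dual graph identified with $\Gamma$ are parameterized by the node parameters $0<|t_e|<1$. The nodal curve is ordinary, so the logarithmic differentials form a constant \'etale group over this polydisc, identified with $H_1(\Gamma,\F_p)$ by residues. If $j$ is nowhere zero, the corresponding differential has exactly one zero $x_v$ over each component.

We now impose the existence of $h$. For each integer flow $w$, there is an automorphic unit $G_w$ on the universal cover of $X$ with slope $w_e$ along the lifts of $e$. These are the theta functions of the Schottky group, and they depend analytically on $t$ \cite{mumford,gvdp}. The lift of any map $X\to E$ is a constant multiple of some $G_w$. This remains true over an Artinian base, because a function with constant additive periods is bounded, hence constant.

For an edge $e\colon a\to b$, the ratio of the values of $G_w$ at adjacent lifts of $x_b$ and $x_a$ is analytic in $t$, with absolute value $|t_e|^{w_e}$. So it equals $t_e^{w_e}U_e(t)$ for a unit $U_e\in\cO_K[[t]]$. Therefore a multiple of $G_w$ descends to a map with $h(x_i)=y_i$ exactly when there are integers $l_e$ such that
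\begin{align}\label{binomial}t_e^{w_e}U_e(t)=\fq^{l_e}\,y_b/y_a\qquad\textrm{for all }e\colon a\to b.\end{align}
Taking absolute values, each edge must have either $w_e>0$ and $l_e\geq0$, or $w_e<0$ and $l_e<0$. In that case (\ref{binomial}) defines a finite flat $\cO_K$-scheme with special fiber $\{t_e^{|w_e|}=0\}$. So its solutions have total length $\prod|w_e|$.

Over the annulus $|\fq|<|\cdot|<|y_n|$, the edge $e$ contributes $|l_e|$ annuli, each of degree $|w_e|$. Adding up degrees and residues gives $\deg h=\sum w_el_e$ and $a=\sum j_el_e$. For either sign of $w_e$,
$$\sum_{l_e}|w_e|\,\zeta^{j_el_e}q^{w_el_e}=\frac{w_e}{1-\zeta^{j_e}q^{w_e}}.$$
Hence $\sum_{a,m}\zeta^aT_a(m)q^m=F_g^\vee$, which is the second formula. The covers counted by $N_{g,d}(E)$ are the tuples with $\eta=dh$, that is, with $j\equiv w$ mod $p$. This gives the first. \end{proof}

\section{Exact differentials and supersingular curves}

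Now let $E/k$ be arbitrary. Let $L\supset k$ be algebraically closed, with $y\in E^n(L)$ generic over $k$. The {\it dimension} of an object over $L$ is the least transcendence degree over $k$ of a field of definition. Every non-constant map to $E$ factors as $\Fr^i\circ h$, where $h$ is a separable map to a Frobenius conjugate of $E$. We call $h$ its {\it separable part}. Conjugate curves have the same Hurwitz numbers.

Let $\epsilon\in H^1(E,\cO)$ be dual to $dz$, so that $\Tr_hu=\langle h^*\epsilon,u\rangle\,dz$. If $u$ is holomorphic and exact, the differences of its local primitives define a class $\partial u\in H^1(X^{(p)},\cO)$. Over a field, $\partial$ identifies the exact holomorphic differentials with the kernel of Frobenius. Set
$$Q(u):=\langle\partial u,u^{(p)}\rangle.$$
When $E$ is supersingular, $dz$ is exact, and we scale it so that $\partial(dz)=\epsilon^{(p)}$. Then $\partial(dh)=(h^*\epsilon)^{(p)}$, and so $Q(dh)=\deg h$ in $\F_p$.

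The genericity of $y$ enters mainly through the next statement, whose proof is in Appendix A.

\begin{proposition}\label{key} Let $h\colon X\to E$ be a non-constant map from a smooth connected curve over $L$, of any genus. Let $u\neq 0$ be an exact meromorphic differential whose zeroes $x_1,\dots,x_m$ are simple, and suppose $(h(x_i))\in E^m$ is generic over $k$.
\begin{enumerate}
\item The curve $E$ is supersingular, $u$ is holomorphic, and $(X,x,h)$ is algebraic over $k(h(x_1),\dots,h(x_m))$.
\item Suppose further that $h$ is separable, $X$ has genus at least two, and $Q(u)=0$. Then the exact holomorphic differentials are the multiples of $dh$, and $p\mid\deg h$. Moreover, there is a holomorphic $u_2$ with $\cC u_2=u^{(p)}$, and $u,u_2$ span the nilpotent part of $\cC$ on $H^0(X,\omega)$.
\end{enumerate} \end{proposition}

Let $\cE$ be the universal deformation of $E$ over $k[[s]]$, with $\cC\,dz=A\,dz^{(p)}$. If $E$ is supersingular, the Hasse invariant $A$ vanishes simply by Igusa's theorem, and we take $A=s$. Extend scalars to $L[[s]]$ and lift the $y_i$ to sections. The generic fiber of $(\cE,y)$ is then generic over $k$, so Proposition \ref{tate} applies to it. We will use conservation of mass in the following form. If a separated Deligne-Mumford stack is flat and quasi-finite over $L[[s]]$, and every point of its generic fiber specializes, then its two fibers have equal mass.

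Let $\cP$ be the stack of smooth genus $g$ curves with distinct points $x_1,\dots,x_n$ whose sum is the divisor of a differential $u$. It is \'etale over the projectivized Hodge bundle, hence smooth of dimension $4g-4$. We choose $u$ locally; the definitions below are independent of the choice when $t$ scales inversely to $u$. Let $\cF_d$ be the stack over $L[[s]]$ of tuples $(X,x,f,t)$, where $(X,x)\in\cP$, the map $f\colon X\to\cE$ has degree $d$, and
$$f(x_i)=y_i,\qquad df=tu,\qquad\cC u=A\,t^{p-1}u^{(p)}.$$
Where $t\neq0$, the last equation follows from the second. There $\cF_d$ is the Hurwitz stack, and it is \'etale over $L[[s]]$. By Proposition \ref{key}, there are no points with $t=0$ in the generic fiber, and finitely many in the special fiber.

\begin{lemma}\label{proper} Every point of the generic fiber of $\cF_d$ specializes. \end{lemma}

\begin{proof} Since $E$ contains no rational curves, $f$ extends to the stable model of $(X,x)$. Apply Lemma \ref{levels} to $\eta=df$, for which all $\delta_v\geq0$. If all $\delta_v=0$, then each $u_v$ is a multiple of $d(f|_{X_v})$. It has no poles, so there are no nodes. Otherwise choose $\delta_v$ maximal. Then $f|_{X_v}$ is non-constant because $X_v$ has two marked points. By Proposition \ref{key}, $u_v$ is holomorphic, so again there are no nodes. The equations of $\cF_d$ hold in the limit by continuity. \end{proof}

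If $E$ is ordinary, $\cF_d$ has no points with $t=0$, so $N_{g,d}(E)=[q^d]F_g$. This proves the ordinary case of Theorem \ref{main}. {\it From now on $E$ is supersingular.} If $p\nmid d$, there are no inseparable maps, and the same conclusion holds. For $p\mid d$, we must find the mass of the points with $t=0$.

A deformation of a map with $h(x_1)=y_1$ over a given deformation of $(X,x)$ is unique if it exists. So over a complete local ring $(\Lambda,\m)$, such deformations are represented by a quotient $\Lambda/I$. Recall that the components of the obstruction to lifting from $\Lambda/I$ to $\Lambda/\m I$ generate $I$. Write $\cO(-x)=\cO(-\sum x_i)$, and note that $h^1(\cO(-x))=3g-3$.

\begin{lemma}\label{obstruction} Let $(X,x)$ be defined over a complete Noetherian local $L[[s]]$-algebra $\Lambda$, and let $h$ be a map from its closed fiber to $E$ with $h(x_i)=y_i$. Suppose we are given one of the following:
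\begin{enumerate}
\item a differential $\eta$ on $X$ lifting $dh$, with $\cC\eta=s\,\eta^{(p)}$;
\item a class $b\in H^1(X,\cO)$ lifting $h^*\epsilon$, with $\Fr\,b=s\,b$.
\end{enumerate}
Then the locus where $h$ deforms with $h(x_i)=y_i$ and $dh=\eta$, respectively $h^*\epsilon=b$, is defined by $3g-3$ equations. \end{lemma}

\begin{proof} (1) Over a small extension, lift $h$ to maps $h_U$ on affine open sets, each containing at most one $x_i$. Then $\cC(\eta-dh_U)=s(\eta-dh_U)^{(p)}=0$. So we can adjust $h_U$ to satisfy $dh_U=\eta$, and then $h_U(x_i)=y_i$. The differences of these lifts have derivative zero and vanish at the $x_i$. The obstruction is their class in $H^1(X^{(p)},\cO(-x))$.

(2) Translate so that $y_1=0$. The Verschiebung $\cE^{(p)}\to\cE$ is a torsor under the Cartier dual $G$ of $\ker\Fr$, which is the kernel of $z\mapsto z^p-sz$ on $\mathbb{G}_a$. From this presentation, $G$-torsors on $X$ trivialized at $x_1$ have no automorphisms, and are classified by the $b\in H^1(X,\cO)$ with $\Fr\,b=sb$. The Verschiebung is non-trivial, so it has class $\epsilon$ after scaling by $\F_p^\times$. Let $P$ be the torsor with class $b$. Pointed maps with $h^*\epsilon=b$ are then the pointed sections of the smooth fibration $(P\times\cE^{(p)})/G\to X$. Their obstructions lie in $H^1(X,\cO(-x_1))$. This gives $g$ equations, and the other marked points give $n-1$ more. \end{proof}

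Let $\cP^{ex}\subset\cP$ be the locus $\cC u=0$. Let $\cB_m$ be the stack of $(X,x)\in\cP^{ex}$ together with a degree $m$ map $h\colon X\to E$ such that $h(x_i)=y_i$. It is zero-dimensional by Proposition \ref{key}.

\begin{proposition}\label{exactcount} We have $\sum_m{\rm mass}(\cB_m)\,q^m=-F_g^\vee(q)$. \end{proposition}

\begin{proof} Adjoin $\sigma$ with $\sigma^{p-1}=s$, so that $\sigma\,dz$ is logarithmic. Let $\cT$ be the stack over $L[[\sigma]]$ of tuples $(X,x,h,t)$ with $(X,x)\in\cP$, $\deg h=m$, and
$$h(x_i)=y_i,\qquad\cC u=t^{p-1}u^{(p)}.$$
Then $\eta=tu$ is logarithmic, and $\cB_m=\{\sigma=t=0\}$. Put $\theta=\langle h^*\epsilon,u\rangle$. By Proposition \ref{key}, $t$ is invertible on the generic fiber. So the closed substacks $\cT_0=\{\theta=0\}$ and $\cT_1=\{t\theta=\sigma\}$ have generic fibers of mass $T_0(m)$ and $T_1(m)$.

A non-constant map to $E$ from a curve of genus $\gamma$ has dimension at most $2\gamma-2$, the length of the normal sheaf of its separable part. A curve has only finitely many logarithmic differentials with given poles. So the points of the special fiber with $t\neq0$ are algebraic over $k(y)$, and $\cT$ is quasi-finite.

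We claim that every point of the generic fiber specializes. If some $\delta_v>0$, we argue as in Lemma \ref{proper}. Otherwise each $u_v$ may be taken logarithmic, and $X_v$ carries $2g_v-2+\nu_v\geq1$ marked points. Let $k_v$ be the algebraic closure of the field generated over $k$ by their images. If $h|_{X_v}$ is non-constant, this map together with the $\nu_v$ branches of nodes has dimension at most $2g_v-2+\nu_v$, and it determines $u_v$ up to finite ambiguity. So equality holds, and the branches map to independent generic points of $E$, defined over $k_v$. If $h|_{X_v}$ is constant, the branches map to some $y_i\in E(k_v)$. As $k_v\cap k_{v'}=k$ for $v\neq v'$, no node joins different components. The reduction is thus irreducible, and independence excludes self-nodes. This proves the claim.

Now fix a point of the special fiber. Deform $(X,x)\in\cP$, the scalars $\sigma$ and $t$, and the class $b=h^*\epsilon\in H^1(X,\cO)$ independently. This gives a regular local ring of dimension $5g-2$. In it, $\cT$ is defined by the $g$ equations $\cC u=t^{p-1}u^{(p)}$, the $g$ equations $\Fr\,b=sb$, and the $3g-3$ equations of Lemma \ref{obstruction}(2). Modulo the first group, one equation of the second group reads
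$$\langle\Fr\,b-sb,u\rangle=t^{p-1}\theta^p-s\theta=\theta\,\big((t\theta)^{p-1}-\sigma^{p-1}\big).$$
Let $Y$ be the quotient by the other $5g-4$ equations. Since $\cT$ is quasi-finite, $Y$ is a complete intersection of dimension two, and $Y/\sigma$ is one of dimension one. The local rings of $\cT_0$ and $\cT_1$ are $Y/\theta$ and $Y/(t\theta-\sigma)$, so they are flat over $L[[\sigma]]$. The lengths of their special fibers differ by
$$\len Y/(\sigma,t\theta)-\len Y/(\sigma,\theta)=\len Y/(\sigma,t).$$
Summing over all points gives $T_1(m)-T_0(m)={\rm mass}(\cB_m)$. Now apply Proposition \ref{tate}. \end{proof}

We recall some facts on de Rham cohomology \cite{katz}. The Cartier operator extends to a surjection $\cC\colon H^1_{dR}(X)\to H^0(X^{(p)},\omega)$. It is horizontal for the Gauss-Manin connection on the source, and for the connection killing every $u^{(p)}$ on the target. Both $\ker\cC$ and $H^0(X,\omega)$ are Lagrangian. For exact holomorphic $u$, we have $\langle u,b\rangle=\pm\langle\partial u,\cC b\rangle$. For holomorphic $\alpha,\beta$ and a vector field $\xi$ on the base,
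\begin{align}\label{ks}\langle\nabla_\xi\alpha,\beta\rangle=\pm\langle\ks(\xi),\alpha\beta\rangle,\end{align}
where $\ks$ is the Kodaira-Spencer map.

It follows that $\cP^{ex}$ is smooth of dimension $3g-4$. Indeed, the derivative of its equation is $\xi\mapsto\cC\nabla_\xi u$. A functional vanishing on the image is given by a class $\phi\in\ker\cC$. Varying $u$ on a fixed curve shows that $\phi$ is holomorphic. Varying the curve then gives $u\phi=0$ by (\ref{ks}), so $\phi=0$.

\begin{proposition}\label{length} The stack $\cF_{pm}$ is flat over $L[[s]]$. Let $(X,x,f)$ be a point of its special fiber with $t=0$. Write $f=\Fr\circ f'=\Fr^i\circ h$ with $h$ separable, and let $\ell$ be the length at $(X,x,f')$ of the stack $\cB_m$ for the conjugate of $(E,y)$. Then the special fiber has length
$$p^{3g-4}\,\ell+\begin{cases}p^{i(3g-5)}&\textrm{if }Q(u)=0,\\0&\textrm{otherwise.}\end{cases}$$ \end{proposition}

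\begin{proof} By Lemma \ref{obstruction}(1), $\cF_{pm}$ is defined by $g+(3g-3)$ equations in the regular ring of dimension $4g-2$ which parameterizes $(X,x,s,t)$. Being quasi-finite, it is flat. In particular $t$ is not a zero divisor on it. Since $t\langle f^*\epsilon,u\rangle=\deg f=0$, we get
\begin{align}\label{tracezero}\langle f^*\epsilon,u\rangle=0\quad\textrm{on }\cF_{pm}.\end{align}

Let $S$ be the complete local ring of $\cP^{ex}$, so that the special fiber is $S[[t]]/J$ for an ideal $J$. Let $o$ be the obstruction of Lemma \ref{obstruction}(1) over $S[[t]]/\m J$. Pull back local primitives of $dz$ by the local lifts of $f$. The results are local primitives of $tu$, and comparing them on overlaps gives
$$t\,\partial u=\pm o+(f^*\epsilon)^{(p)}\quad\textrm{in }H^1(X^{(p)},\cO).$$
The last term makes sense because $p$th powers modulo $\m J$ depend only on classes modulo $J$. Pair with $u^{(p)}$ and use (\ref{tracezero}). We find that $tQ$, where $Q=Q(u)\in S$, is one of the $3g-3$ components of $o$. The other $3g-4$ define a one-dimensional complete intersection, so
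\begin{align}\label{split}\len S[[t]]/J=\len S[[t]]/(J,t)+\len S[[t]]/(J,Q).\end{align}

A deformation of $f$ with $df=0$ is the same as a deformation of $f'^{(p)}$ over $X^{(p)}$. So if $S/I$ is the local ring of $\cB_m$, the first term of (\ref{split}) is the length of $S/I^{[p]}$, where $I^{[p]}$ is generated by the $p$th powers of $I$. Since $S$ is regular, this length is $p^{3g-4}\ell$.

The second term vanishes if $Q$ is a unit. Otherwise Proposition \ref{key}(2) applies to $h$, and we take $u=dh$ at the closed point. Since $\cC$ has rank $g-1$ there, any exact holomorphic differential over a quotient of $S$ is a multiple of $u$. So the second term is the length of the locus in $S/Q$ where $f$ deforms with $f(x_j)=y_j$ for all $j$. The obstructions for this problem lie in $H^1(X,\cO(-x))$. Let $\mathfrak{n}$ be the subspace annihilating $u$ and $u_2$. It has dimension $3g-5$. Frobenius is bijective on $\mathfrak{n}$, because $u$ and $u_2$ span the nilpotent part of $\cC$ on $H^0(\omega(x))$.

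Extend $u_2$ to a de Rham class $\tilde u$ over $S$ with $\cC\tilde u=u^{(p)}$, so that $Q=\pm\langle u,\tilde u\rangle$. Both $u$ and $\nabla\tilde u$ lie in $\ker\cC$. Hence $\xi Q=\pm\langle\ks(\xi),uu_2\rangle$ at the closed point. The tangent space of $S$ is identified by $\ks$ with the annihilator of $u^2$. Therefore $S/Q$ is regular of dimension $3g-5$, and its tangent space is the annihilator of $u^2$ and $uu_2$.

The first order obstruction to deforming $h$ along $\xi$ has image $\pm\ks(\xi)\cdot u$ in $H^1(X,\cO)$. So on this tangent space it takes values in $\mathfrak{n}$. It is injective, since a deformation of $h$ is still ramified at the $x_j$ and the Hurwitz stack is \'etale over $E^n$. Thus, over $S/Q$, the map $h$ deforms exactly modulo $I_0=\m$, and its obstruction is $\sum\nu_r\otimes g_r$ for a basis $\nu_r$ of $\mathfrak{n}$ and generators $g_r$ of $I_0$.

Suppose a map has an obstruction of this form for an ideal $I_j$. Its composite with $\Fr$ deforms modulo $I_j^{[p]}$. Composing local lifts with $\Fr$ shows that the obstruction modulo $\m I_j^{[p]}$ is $\sum\Fr(\nu_r)\otimes g_r^p$. The $\Fr(\nu_r)$ are again a basis of $\mathfrak{n}$. By Nakayama's lemma, the composite deforms exactly modulo $I_{j+1}=I_j^{[p]}$. By induction, $f$ deforms exactly modulo $\m^{[p^i]}$, which has colength $p^{i(3g-5)}$. \end{proof}

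\begin{proof}[Proof of Theorem \ref{main}] It remains to find $D(q):=\sum_mN_{g,pm}(E)\,q^m$ for supersingular $E$. By Proposition \ref{key}(2) and the identity $Q(dh)=\deg h$, the points with $t=Q(u)=0$ are exactly the maps $\Fr^i\circ h$, where $i\geq1$ and $h$ is a simply branched cover of degree divisible by $p$, ramified at the marked points. Conservation of mass for $\cF_{pm}$, with Propositions \ref{tate}, \ref{exactcount}, and \ref{length}, gives
$$F_g|U_p=D(q)-p^{3g-4}F_g^\vee(q)+\sum_{i\geq1}p^{i(3g-5)}D(q^{p^i}).$$
Hence $D(q)=\Theta_g(q)-p^{3g-5}\Theta_g(q^p)$. The full generating function is $F_g(q)-(F_g|U_p)(q^p)+D(q^p)$, which is the stated formula. Its modularity follows from Proposition \ref{modular}. \end{proof}

\begin{remark} The rotation operator of \cite{engel2} is defined for every order, but elliptic orbifolds exist only in orders $1,2,3,4,6$. Proposition \ref{exactcount} gives a rotation trace an enumerative meaning in every odd prime order. \end{remark}

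\section*{Appendix A.}

Here we prove Proposition \ref{key}. Let $h\colon X\to E$ be separable, and let $X$ have any genus $g\geq2$. Write $R=\sum m_xx$ for the divisor of $dh$. We may assume $(X,h)$ is defined over the function field $K$ of its closure in an \'etale chart of the stack of maps. Points and vector spaces are taken over $\overline K$.

The $k$-derivations of $K$ span a subspace $\ft$ of the deformation space $H^0(\cO_R)$ of $h$, and $\dim\ft$ is the dimension of $(X,h)$. Explicitly, the component $\xi_x$ of $\xi$ is the contraction of $h^*dz$ with a lift of $\xi$ which is regular at $x$. The space $H^0(\omega|_R)$ has dimension $2g-2$ and carries the perfect pairing
$$(\alpha,\beta)=\sum_{x\in R}\Res_x\frac{\alpha\beta}{dh}.$$
In these terms (\ref{ks}) reads $\langle\nabla_\xi\alpha,\beta\rangle=\pm(\xi\alpha,\beta)$.

Let $\Ex$ be the space of exact holomorphic differentials, $r$ its dimension, and $V$ its image in $H^0(\omega|_R)$. Then $\dim V=r$ if $E$ is ordinary, and $\dim V=r-1$ if $E$ is supersingular. Since $\ker\cC$ is horizontal and Lagrangian, $\ft V\subset V^\perp$.

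\begin{alemma}\label{weak} We have $\dim\ft\leq2g-2-\dim V$. \end{alemma}

\begin{proof} Let $\ft_x$ be the projection of $\ft$ to $\cO_{R,x}$. We first restrict the orders of its elements. After a separable extension of $K$, the point $x$ is defined by $\tau^{p^e}=a$ in an \'etale coordinate $\tau$, where we take $a=0$ if $e=0$. Then $dh$ is a unit times $(\tau^{p^e}-a)^{m_x/p^e}d\tau$. Lift $\xi$ so that it kills $\tau$. Then $d\xi_x$ is the Lie derivative of $dh$. So $d\xi_x$ is divisible by $dh$, unless $e>0$ and it has order $m_x-p^e$. Thus every order occurring in $\ft_x$ is divisible by $p$, except possibly $m_x-p^e+1$ when $e>0$. The exception requires $p\mid m_x$.

Let $o_x\leq m_x$ be the least order of $V$ at $x$, and choose $v\in V$ attaining all these orders. Let $\ft'_x\subset\ft_x$ consist of the elements of order at least $m_x-2o_x$. Counting the possible orders gives $\dim\ft_x'\leq o_x$, because $p\geq3$. Let $J$ be the space of jets of order at least $m_x-o_x$ at each $x$. Then $J\subset V^\perp$ and $\dim J=\sum o_x$. The kernel of the map $\ft\to V^\perp/J$ sending $\xi\mapsto\xi v$ lies in $\bigoplus\ft'_x$. Hence $\dim\ft\leq\dim V^\perp$. \end{proof}

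\begin{alemma}\label{strict} Suppose $E$ is supersingular, $r\geq2$, some element of $\Ex$ has simple zeroes, and $Q$ vanishes identically on $\Ex$. Then the inequality of Lemma \ref{weak} is strict. \end{alemma}

\begin{proof} The vanishing of $Q$ means that $\langle\partial\phi,\phi'^{(p)}\rangle=0$ for all $\phi,\phi'\in\Ex$. By duality, $\Ex^{(p)}\subset\cC H^0(\omega)$. So the space $\Ex_2$ of holomorphic $\alpha$ with $\cC\alpha\in\Ex^{(p)}$ has dimension $2r\leq g$. For such $\alpha$ we have $\cC\nabla_\xi\alpha\in\Ex^{(p)}$. Hence $\nabla_\xi\alpha$ lies in $H^0(\omega)+\ker\cC$, which is orthogonal to $\Ex$. Taking $u\in\Ex$ general, we obtain
\begin{align}\label{ex2}\Ex_2|_R\subset(\ft u)^\perp.\end{align}

Suppose that equality holds in Lemma \ref{weak}. By its proof, $\dim\ft_x'=o_x$ and $\bigoplus\ft'_x\subset\ft$. Here $o_x\leq1$. Let $Z=\{x:o_x=1\}$.

We first show that $m_x=1$ on $Z$. Let $Z'\subset Z$ consist of the points where $\ft'_x$ has order $m_x-1$. These lines span the kernel of multiplication by $u$ on $\ft$, so $\dim(\ft u)^\perp=\dim V+|Z'|$. For $x\in Z'$ we have $p\mid m_x-1$, and $\ft_x$ consists of series in $\tau^p$, where $\tau$ is a uniformizer. So the jet $\lambda_x=\tau^{1-m_x}d\tau\cdot dh/u$, supported at $x$, lies in $(\ft u)^\perp$. It does not vanish at $x$. Therefore $V$ and the $\lambda_x$ span $(\ft u)^\perp$, and any element of $(\ft u)^\perp$ vanishing on $Z'$ lies in $V$. If $x\in Z$ had $m_x\geq2$, this would apply to the jet $\tau^{m_x-1}d\tau$ at $x$. We would get $\phi\in\Ex$ such that $\phi/dh$ has a single simple pole, which is impossible.

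Put $R'=R-Z$. Then $u$ is a unit on $R'$, and $\ft=H^0(\cO_Z)\oplus\ft''$, where $\ft''u$ is the orthogonal complement of $V$ in $H^0(\omega|_{R'})$. By (\ref{ex2}), $\Ex_2|_{R'}=V$. So
$$\Ex_2=\Ex+U\,dh,$$
where $U$ is the space of functions $f$ with poles only on $Z$ and $f\,dh\in\Ex_2$.

Let $D$ be the derivation dual to $dh$. Since $D^p=0$, Cartier's formula gives $\cC(f\,dh)=-(D^{p-1}f)\,dh^{(p)}$. Extend a derivation $\xi\in\ft''$ of $K$ to $K(X)$ by letting it kill $k(E)$. It commutes with $D$, and it is regular away from $R'$. The identity $\xi(D\tau)=D(\xi\tau)$ shows that it preserves simple poles on $Z$. At $x\in R'$, the derivation $\xi+\xi_xD$ is regular. Thus for $f\in U$, the differential $(\xi f)\,dh$ is holomorphic, and its jet on $R'$ is $-\xi\cdot c$, where $c=df|_{R'}$. It lies in $\Ex_2$ by Cartier's formula, because $\xi$ kills $p$th powers. Hence $\ft''c\subset V$.

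We claim $c=0$. The module $M$ generated by $c$ consists of the jets whose ratio with $dh$ has poles bounded by some divisor $0\leq\Delta\leq R'$. Put $l=\dim(V\cap M)$, so that $h^0(\Delta)\geq l+1$. By duality $\dim\ft''c=\deg\Delta-l$. As $\ft''c\subset V\cap M$, we get $\deg\Delta\leq2l$. If $c\neq0$, then $Z$ is non-empty and $0<\Delta<R$. So $X$ is hyperelliptic by Clifford's theorem. Then $\ks(\ft)$ lies in the $(2g-1)$-dimensional invariant part of $H^1(T_X)$ and annihilates $dh\cdot H^0(\omega)$. The kernel of $\ks$ is at most a line, so $\dim\ft\leq g$. But $\dim\ft=2g-1-r>g$, since $4\leq2r\leq g$. This proves the claim. It follows that the derivations in $\ft''$ preserve $U$.

The closure of $(X,h)$ is stable under translations of $E$, since otherwise a generic translate would violate Lemma \ref{weak}. So $1\in\ft$, and $\ft''$ contains a derivation $\xi$ equal to $1$ on $R'$. Then $\rho=\xi+D$ is regular along $R'$ and commutes with $\xi$. For $f\in U$, the function $D^{p-1}f=(\rho-\xi)^{p-1}f$ is therefore regular along $R'$. Since $\cC$ maps $U\,dh$ onto $\Ex^{(p)}$, every ratio $\phi/dh$ with $\phi\in\Ex$ is regular along $R'$. It is also regular on $Z$, hence constant. This contradicts $r\geq2$. \end{proof}

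\begin{proof}[Proof of Proposition \ref{key}] We may replace $h$ by its separable part. Lemma \ref{weak} also holds in genus one, where $(X,h)$ has dimension zero and $V=0$. Let $u$ have $\nu$ poles of total order $P$, so that $m=2g-2+P$. Exact differentials have no residues, so those with poles bounded by the poles of $u$ form a space of dimension at most $r+P-\nu$. Choosing in turn $(X,h)$, the poles, and $u$ up to scale, we find
$$m\leq\dim(X,x,h)\leq(2g-2-\dim V)+\nu+(r+P-\nu-1).$$
The right side is $m-1$ if $E$ is ordinary and $m$ if $E$ is supersingular. So $E$ is supersingular and all the estimates are sharp. In particular $(X,x,h)$ is algebraic over the field generated by the $h(x_i)$.

If $\nu>0$, sharpness says that the poles are generic points of $X$, and that every residueless principal part occurs. So there is an exact differential $d\psi$ whose only pole is a double pole, at a point where $dh\neq0$. The polar parts of $\psi$ are $p$th powers, apart from one simple pole at that point. A $p$th power times $dh$ is exact and has no residue. Thus $\psi\,dh$ has exactly one non-zero residue, which is absurd. This proves (1).

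For (2), suppose $r\geq2$. If $Q$ does not vanish identically on $\Ex$, the condition $Q(u)=0$ improves our estimate by one. If it does, Lemma \ref{strict} improves it. Either contradicts sharpness. So $r=1$, we may take $u=dh$, and $\ft=H^0(\cO_R)$ with $R$ reduced. Also $\deg h=Q(dh)=0$ in $\F_p$.

The space $\cC H^0(\omega)$ is the annihilator of $\partial(dh)=(h^*\epsilon)^{(p)}$, so it is the twist of the space of differentials of trace zero. Hence $u_2$ exists, and it remains to show that $\Tr_hu_2\neq0$. Let $b$ be the pullback of a class in $H^1_{dR}(E/k)$ which $\cC$ sends to $dz^{(p)}$. Then $b$ is horizontal, and $\langle u_2,b\rangle$ is a non-zero constant times $\Tr_hu_2/dz$. Both $\nabla_\xi u_2$ and $b-u_2$ lie in $\ker\cC$, so
$$\xi\langle u_2,b\rangle=\langle\nabla_\xi u_2,u_2\rangle=\pm(\xi u_2,u_2).$$
If the trace were zero, $u_2$ would vanish on $R$. It would then be a multiple of $dh$, contradicting $\cC u_2\neq0$. \end{proof}

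\section*{Appendix B.}

We evaluate the formulas in genus two, where $\Gamma$ consists of three parallel edges. Put $G_k=\sum_dd\,\sigma_k(d)q^d$ and $E_2=1-24\sum_d\sigma_1(d)q^d$. For $f$ of level one and weight $\kappa$, write $f^*=f|W_p=p^{\kappa/2}f(q^p)$. With $c_w=w/(1-q^w)$, the differential equation of the Weierstrass function gives
$$\sum_{a+b=w,\ ab\neq0}c_ac_b=\tfrac16(w^2-E_2)\,c_w\qquad\textrm{for }w\neq0.$$
We also have $\sum c_wc_{-w}=2G_1$ and $\sum w^2c_wc_{-w}=2G_3$. Inclusion-exclusion over the edges with $p\mid w_e$ yields
$$18F_2=G_3-E_2G_1+(2-3p)\,G_3^*+(3E_2-2E_2^*)\,G_1^*.$$
The first two terms give the count over $\C$.

The operator $U_p+p^2W_p$ sends a level one form $f$ of weight six to its Hecke transform, and sends $f^*$ to $p^2(p+1)f$. It sends $E_2G_1^*$ to $p^2(p+1)E_2G_1$. Now $E_2G_1=6G_1'-5G_3$, where $G_1'=\sum d^2\sigma_1(d)q^d$. The Hecke eigenvalues of $G_3$ and $G_1'$ are $p(1+p^3)$ and $p^2(1+p)$. The terms in $G_1'$ cancel, leaving
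$$\Theta_2=\tfrac16\,p(p^2-1)(p-2)\,G_3.$$
Therefore a supersingular curve $E$ has
$$N_{2,pm}(E)=\tfrac16\,p(p^2-1)(p-2)\;m\,\big(\sigma_3(m)-\sigma_3(m/p)\big),$$
where $\sigma_3(m/p)=0$ if $p\nmid m$. Setting $p=3$ gives the table in the introduction.

\end{document}
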